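\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{D}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\dist}{\mathsf d}
\newcommand{\rk}{\mathsf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\mm}{\mathfrak m}
\newcommand{\di}{\mathop{}\!\mathrm d}
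\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Ricm}{\Ric_-}

\title[Limits under an $L^1$ Ricci bound]{Limits of manifolds with an $L^1$ bound on the negative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the limits of closed Riemannian $n$-manifolds whose negative Ricci curvature is bounded in mean and whose Dirichlet energies converge compactly. No smallness, doubling, Poincar\'e or non-collapsing assumption is made. The limit is rectifiable, of dimension at most $n$. Its energy is the sum of a Riemannian energy and a jump term, whose total intensity is bounded by the part of the curvature that concentrates. The dimension can change only through jumps. Under an $L^p$ bound with any $p>1$ there are no jumps, and a spectral gap forces the dimension to be constant. For $p<1$ rectifiability fails.
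\end{abstract}

\maketitle

\section*{Introduction}

This paper is about limits of closed manifolds for which only the mean value of the negative Ricci curvature is controlled. We show that the rectifiability theorem of J.~Cheeger and T.~Colding, and the constancy of the dimension due to T.~Colding and A.~Naber, have counterparts in this setting.

\medskip
\textbf{Lower Ricci bounds.} A measured Gromov--Hausdorff limit of $n$-manifolds with $\Ric\ge -K$ is covered, up to a null set, by bi-Lipschitz images of subsets of Euclidean spaces, and its energy has a Riemannian expression in these charts \cite{CC}. All the charts have the same dimension \cite{CN}. Both facts extend to $\mathrm{RCD}$ spaces \cite{MN,BS}. The proofs start from volume doubling and from a splitting theorem for tangent cones.

\medskip
\textbf{Integral and Kato bounds.} Let $\Ricm$ be the least non-negative function such that $\Ric\ge-\Ricm g$. P.~Petersen and G.~Wei \cite{PW1,PW2} began to extend the theory to manifolds on which $\Ricm$ is small in $L^p$ for some $p>n/2$; see also \cite{TZ,Ket}. Building on \cite{Car,Rose}, G.~Carron, I.~Mondello and D.~Tewodrose \cite{CMT1} replaced this norm by the Kato constant
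\[
\mathrm k_T(M,g)=\sup_{x\in M}\int_0^T (e^{-t\Delta}\Ricm)(x)\di t .
\]
They proved that Kato limits are rectifiable \cite{CMT2}, and then that a dimensional smallness condition on $\mathrm k_T$ makes a manifold bi-Lipschitz to an $\mathrm{RCD}$ space \cite{CMT3}. This approach has been carried over to tamed spaces \cite{BRRT}.

In all these works the hypothesis makes $\Ricm$ small at every point on small scales, and doubling is a consequence. Here we assume only
\begin{equation}\label{L1}\tag{L}
\Lambda:=\sup_\alpha\int_{M_\alpha}\Ricm\di\mu_\alpha<\infty ,
\end{equation}
where $\mu_\alpha$ is the volume measure of the closed manifold $(M^n_\alpha,g_\alpha)$, normalized to have mass one. Since $T\int\Ricm\di\mu\le \mathrm k_T$, this follows from a bound of any size on $\mathrm k_T$. It also follows from a bound of any size in any $L^p(\mu_\alpha)$, $p\ge1$. For surfaces, limits under a bound on the total curvature were described by T.~Shioya \cite{Shi}.

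\medskip
\textbf{Convergence of energies.} When $n\ge3$, condition \eqref{L1} is blind to the Riemannian distance. A handle of size $r$ contributes $O(r^{n-2})$ to the curvature integral, so any two points can be brought together at almost no cost. The capacity of the handle is also $O(r^{n-2})$. This suggests looking at the energies
\[
\cE_\alpha(f)=\int_{M_\alpha}|\nabla f|^2\di\mu_\alpha ,
\]
as in the spectral convergence of \cite{BBG,KK,KS}. Let $\cK_\alpha(m)$ be the set of functions on $M_\alpha$ with $|f|\le1$ and $\cE_\alpha(f)\le m$. We say that the sequence is \emph{tight} if
\begin{equation}\label{T}\tag{T}
\begin{gathered}
\text{for all $m,\delta>0$ there is $N$ such that every $\cK_\alpha(m)$}\\
\text{is covered by $N$ balls of radius $\delta$ in $L^2(\mu_\alpha)$.}
\end{gathered}
\end{equation}
This uniform Rellich property is what compact convergence of the energies requires. It holds as soon as the eigenvalues satisfy $\inf_\alpha\lambda_j(M_\alpha)\to\infty$ as $j\to\infty$, at any rate. By itself it gives no control on the dimension of the limit, as Theorem~\ref{thm:sharp} shows.

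\medskip
\textbf{Main results.} We measure the concentration of the curvature by
\[
\Lambda_\infty:=\lim_{L\to\infty}\limsup_\alpha\int_{M_\alpha}(\Ricm-L)_+\di\mu_\alpha\ \le\ \Lambda .
\]

\begin{thmA}\label{thm:main}
Let $\{(M^n_\alpha,g_\alpha)\}_{\alpha\in\N}$ be closed manifolds satisfying \eqref{L1} and \eqref{T}. A subsequence of the energies converges in the Mosco sense to a regular Dirichlet form $(\cE,\cD)$ on a compact metric probability space $(X,\dist,\mu)$ with the following properties.
\begin{enumerate}
\item[(i)] \textbf{Finite jump intensity.} There are a continuous bilinear map $\Gamma:\cD\times\cD\to L^1(\mu)$ and a measure $J$ on $X\times X$ such that, for continuous $f\in\cD$,
\[
\cE(f)=\int_X\Gamma(f)\di\mu+\iint(f(x)-f(y))^2\di J(x,y).
\]
Moreover $J(X\times X)\le C_0\Lambda_\infty$, where $C_0$ is an absolute constant.
\item[(ii)] \textbf{Rectifiability.} Up to a null set, $X$ is a countable disjoint union of Borel sets $X_i$ carrying bi-Lipschitz charts $u_i:X_i\to\R^{k_i}$, $0\le k_i\le n$. The components of $u_i$ are restrictions of elements of $\cD$, and $u_i$ maps $\mu$ to a measure equivalent to the Lebesgue measure on $u_i(X_i)$.
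\item[(iii)] \textbf{Riemannian structure.} There is a measurable Riemannian metric $g_i$ on $u_i(X_i)$ such that, for every $f\in\cD$, the function $f\circ u_i^{-1}$ is approximately differentiable almost everywhere and
\[
\Gamma(f)\circ u_i^{-1}=|d(f\circ u_i^{-1})|^2_{g_i}.
\]
\item[(iv)] \textbf{The dimension changes only by jumps.} Let $X^k$ be the union of the $X_i$ with $k_i=k$. Then $\one_{X^k}\in\cD$, $\Gamma(\one_{X^k})=0$ and $\cE(\one_{X^k})\le C_0\Lambda_\infty$.
\end{enumerate}
\end{thmA}

Above the endpoint exponent the curvature cannot concentrate, and the picture is the same as for Ricci limit spaces.

\begin{corA}\label{cor:Lp}
Assume \eqref{T} and $\sup_\alpha\int\Ricm^p\di\mu_\alpha<\infty$ for some $p>1$. Then the limit is strongly local and rectifiable. If moreover $\inf_\alpha\lambda_1(M_\alpha)>0$, then $\mu(X^k)=1$ for one integer $k\le n$.
\end{corA}

The next consequence does not mention the limit space. It applies for instance to the maps given by the first $N$ eigenfunctions, when the corresponding eigenvalues stay bounded.

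\begin{corA}\label{cor:maps}
Assume \eqref{L1} and \eqref{T}, and let $F_\alpha:M_\alpha\to\R^N$ be bounded in $W^{1,2}(\mu_\alpha)$. Every weak limit point of $(F_\alpha)_\#\mu_\alpha$ is concentrated on countably many Lipschitz images of $\R^n$.
\end{corA}

Finally, the exponent $1$ is optimal, and so is the bound on $J$ up to a dimensional factor.

\begin{thmA}\label{thm:sharp}
Let $n\ge3$.
\begin{enumerate}
\item[(i)] The energy $\sum c_{ij}(f_i-f_j)^2$ of any finite connected graph, with any positive vertex masses of sum one, is the limit of a tight sequence of $n$-manifolds with $\Lambda\le C(n)\sum c_{ij}$.
\item[(ii)] Let $0<p<1$ and $d\in\N$. There are a tight sequence of $n$-manifolds with $\int\Ricm^p\di\mu_\alpha\to0$, and maps $F_\alpha$ bounded in $W^{1,2}$, such that $(F_\alpha)_\#\mu_\alpha$ converges to the uniform measure on a $d$-torus in $\R^{2d}$.
\end{enumerate}
\end{thmA}

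That small handles can produce non-local limits is known in homogenization theory; see \cite{Khr,AP} and the references there, and \cite{Mos} for composite media. Theorem~\ref{thm:main} shows that any construction of a non-local limit costs a proportional amount of negative curvature.

Tightness is an assumption, and it cannot be removed from Corollary~\ref{cor:maps}: long circles are flat and equidistribute in any torus. The distance $\dist$ is built from functions of finite energy and is not a limit of Riemannian distances. Statement (iii) does not depend on it. We make no claim about Gromov--Hausdorff tangent cones or volume convergence.

\medskip
\textbf{Outline of proofs.} In the Bochner formula, $\Ricm$ is multiplied by the square of a vector field, so an $L^1$ bound is useful only for bounded fields. We therefore replace the resolvent equation $f+s\Delta f=h$ by a nonlinear one, whose flux equals $\nabla f$ where $|\nabla f|\le K$ and has size about $K$ elsewhere. The Lagrangian is a smooth version of the loss function of P.~J.~Huber \cite{Hub}. Applying the Bochner formula to the flux of a quasilinear equation is a known source of second order estimates \cite{CM,SV}. In our case it shows that, for $K\approx s^{-3/4}$, the set where the flux saturates has capacity bounded independently of $s$. Curvature is used nowhere else. Letting $K\to\infty$ instead gives the bound on the jumps.

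We then compute how the minimal energy varies when $h$ is transported by a Sobolev vector field. A first consequence is that flows almost commute with the linear resolvent. This is an $L^1$ counterpart of the commutator estimate of L.~Ambrosio and D.~Trevisan \cite{AT}. As in the work of E.~Bru\`e and D.~Semola \cite{BS}, constancy of the dimension comes from its invariance under flows. Their Lusin--Lipschitz estimates need doubling, so we transport highly oscillating functions instead.

For rectifiability we use no balls and no tangent cones. We have maps $u$ to $\R^k$ whose gradients span the limit tangent space, and we must show that the conditional measures on their fibres are atomic. We spread a function from one fibre to a neighbourhood of fixed size, using the flow of a dilation field. Its scale-invariant energy turns out to be almost monotone. A non-atomic fibre would then produce too many functions of bounded energy, contradicting \eqref{T}. The last step is the slicing argument of B.~White \cite{Whi} and of L.~Ambrosio and B.~Kirchheim \cite{AK}.

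\medskip
\textbf{Outline of the paper.} Section~1 constructs the limit. Section~2 contains the estimates on a single manifold. Section~3 identifies the limit energy, Section~4 deals with the dimension, and Section~5 proves rectifiability. The examples are in Section~6.

\section{Preliminaries}

Manifolds are smooth, closed and connected. Integrals and $L^p$ norms refer to the normalized volume $\mu$, and $\Delta=-\dv\nabla$.

\subsection{Resolvents and flows}
For $s>0$ the operator $R_s=(1+s\Delta)^{-1}$ has a symmetric Markov kernel. The quadratic form
\begin{equation}\label{eq:Es}
\cE^s(h):=\min_w\big\{\cE(w)+s^{-1}\|w-h\|_2^2\big\}=s^{-1}\int h\,(h-R_sh)\le s^{-1}\|h\|_2^2
\end{equation}
increases to $\cE(h)$ as $s\downarrow0$. For every $w$,
\begin{equation}\label{eq:nearmin}
\cE(w)+s^{-1}\|w-h\|_2^2-\cE^s(h)=\cE(w-R_sh)+s^{-1}\|w-R_sh\|_2^2 .
\end{equation}
We use the same notation for any Dirichlet form.

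If $b$ is a smooth vector field with flow $\Phi_\tau$, we put $T_\tau q=q\circ\Phi_{-\tau}$. For bounded measurable $q$ we have $\frac{d}{d\tau}\int T_\tau q=\int T_\tau q\,\dv b$. Apply this first to $q^2$ and then to $q$. For $|q|\le1$ and $|\tau|\le\ell$ we get
\begin{equation}\label{eq:flow}
\|T_\tau q\|_2^2\le\|q\|_2^2+C\ell,\qquad
\Big|\int T_\tau q-\int q\Big|\le C\ell\,(\|q\|_2^2+\ell)^{1/2},
\end{equation}
where $C$ depends only on $n$ and on a bound for $\|\nabla b\|_2$.

\subsection{The limit space}
Assume \eqref{T}. Choose smooth functions $\phi_{j,\alpha}:M_\alpha\to[-1,1]$, $j\in\N$, with the following property. The index set is a union of finite sets $I(m,l)$, $m,l\in\N$, and for every $\alpha$ the family $\{\phi_{j,\alpha}\}_{j\in I(m,l)}$ is a $1/l$-net of $\cK_\alpha(m)$ contained in $\cK_\alpha(m)$. These functions define maps $\pi_\alpha$ to the cube $\mathbf Q=[-1,1]^\N$, which we equip with the distance
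\[
\dist(x,y)=\sum_j c_j|x_j-y_j|,\qquad c_j=2^{-j}\big(1+\sup_\alpha\|\nabla\phi_{j,\alpha}\|_2\big)^{-1}.
\]
Along a subsequence, $(\pi_\alpha)_\#\mu_\alpha$ converges to a probability measure $\mu$. Let $X$ be its support.

Following \cite{KS}, we write $f_\alpha\to f$ if for each $\delta>0$ there is a continuous $G$ on $\mathbf Q$ with $\|f-G\|_2<\delta$ and $\limsup\|f_\alpha-G\circ\pi_\alpha\|_2<\delta$. For uniformly bounded sequences, this convergence is compatible with integrals and with composition by continuous functions of several variables. Every $f$ with values in a compact interval is the limit of smooth functions with values in the same interval.

By the compactness theorem for $\Gamma$-convergence \cite[Section~2]{KS}, a further subsequence of the $\cE_\alpha$ $\Gamma$-converges to a closed quadratic form $(\cE,\cD)$ on $L^2(X,\mu)$. This means that $\cE(f)\le\liminf\cE_\alpha(f_\alpha)$ whenever $f_\alpha\to f$, and that each $f\in\cD$ has a \emph{recovery sequence} $f_\alpha\to f$ with $\cE_\alpha(f_\alpha)\to\cE(f)$. Truncation shows that $\cE$ is Markovian. Truncating and smoothing, we take recovery sequences to be smooth, with values in the same interval as $f$. By the parallelogram law they form a vector space.

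\begin{prop}\label{prop:limit}
The form $\cE$ is a regular Dirichlet form on $X$, and the coordinates $x_j$ span a dense subspace of $\cD$. If $h_\alpha\to h$, then $R_sh_\alpha\to R_sh$. Equivalently \cite[Theorem~2.4]{KS}, $\cE_\alpha\to\cE$ in the Mosco sense.
\end{prop}

\begin{proof}
We have $\cE(x_j)\le m$ for $j\in I(m,l)$. Let $|f|\le1$ and $\cE(f)<m$. Using a recovery sequence, we see that for each $l$ the function $f$ is within $1/l$ of such an $x_j$ in $L^2$. Hence $f$ is a weak limit in $\cD$ of coordinates. So their span is dense, and polynomials form a core.

By the choice of the nets, every sequence $f_\alpha\in\cK_\alpha(m)$ has a convergent subsequence. If $|h_\alpha|\le1$, this applies to $R_sh_\alpha$. By $\Gamma$-convergence every limit point minimizes \eqref{eq:Es} on $X$, so it is $R_sh$. The general case follows by density.
\end{proof}

\subsection{Conventions}
We fix this subsequence and a non-principal ultrafilter on it. From now on $\lim$ and $\to$ refer to the ultrafilter. We omit the index $\alpha$ from sequences of objects on the $M_\alpha$, and write $\bar f$ for the limit of a sequence $f$. Let
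\begin{align*}
\cS&=\{\text{sequences of functions with $\|f\|_\infty+\|\nabla f\|_2$ bounded}\},\\
\cV&=\{\text{sequences of smooth vector fields with $\|b\|_\infty+\|\nabla b\|_2$ bounded}\}.
\end{align*}
By the choice of the nets, every $f\in\cS$ has a limit $\bar f\in\cD$. If $b,b'\in\cV$, then $\la b,b'\ra\in\cS$. Integration by parts gives
\begin{equation}\label{eq:ibp}
\Big|\lim\int\la\nabla f,b\ra\Big|\le C_b\|\bar f\|_2\qquad(f\in\cS,\ b\in\cV).
\end{equation}

\section{Analytic properties of manifolds with an $L^1$ bound}

In this section $(M^n,g)$ is a single manifold with $\int\Ricm\le\Lambda$.

\subsection{A resolvent with limited flux}
Let $s,K>0$, and let $\vartheta\in(0,1)$ satisfy $2\vartheta\max\Ricm\le s$. Choose a smooth concave function $\varphi$ with $\varphi(p)=p$ on $[0,K]$ and $\varphi'=\vartheta$ on $[2K,\infty)$. Put $F(p)=2\int_0^p\varphi$. For a smooth $h$ with $|h|\le1$, define
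\[
\cJ^s(h)=\min_f\int F(|\nabla f|)+s^{-1}(f-h)^2 .
\]
The parameter $\vartheta$ serves only to make the problem uniformly elliptic, so that the minimizer $f$ is smooth. It satisfies $|f|\le1$ and
\begin{equation}\label{eq:EL}
\dv W=\frac{f-h}{s},\qquad W:=\varphi(|\nabla f|)\frac{\nabla f}{|\nabla f|}.
\end{equation}
Testing with $f$ gives $\|f\|_2\le\|h\|_2$.

Fix a smooth function $\chi_0$ with values in $[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. We attach to $h$ the objects
\begin{gather*}
e=\la W,\nabla f\ra,\qquad m=s^{-1}(f-h)^2,\qquad v=\min(|\nabla f|,K),\\
\chi=\chi_0(|\nabla f|/K),\qquad Y=\chi\nabla f,\\
U=\{|\nabla f|<K\},\qquad B=\{|\nabla f|\ge K/2\}.
\end{gather*}
On $U$ we have $W=\nabla f$. The choice of $\varphi$ gives
\begin{equation}\label{eq:elem}
\begin{gathered}
|Y|^2\le v^2\le|W|^2\le e\le F(|\nabla f|)\le\min(2e,|\nabla f|^2),\\
|W|^2\le 8v^2+2\vartheta e .
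\end{gathered}
\end{equation}
In particular $\int(e+m)\le\cJ^s(h)\le\cE^s(h)\le s^{-1}\|h\|_2^2$. By the choice of $\vartheta$ we also have $2\vartheta\int\Ricm e\le1$.

\subsection{Hessian estimates}

\begin{lemma}\label{lem:hess}
Put $\mathsf H=s^{-2}\|h\|_2^2+8\int\Ricm v^2+1$. Then
\begin{gather}
\int_U|\nabla^2f|^2\le\mathsf H,\qquad \int v^4\le9\mathsf H,\label{eq:H1}\\
\int_Uv^2|\nabla^2f|^2+\int v^4e\le C\,(s^{-3}+K^4\Lambda+K^2),\label{eq:H2}
\end{gather}
with an absolute constant $C$.
\end{lemma}

\begin{proof}
Every smooth vector field satisfies
\begin{equation}\label{eq:bochner}
\dv(\nabla_WW-W\dv W)=\tr(\nabla W\circ\nabla W)+\Ric(W,W)-(\dv W)^2 .
\end{equation}
In our case $\nabla W=S\circ\nabla^2f$, where $S$ is symmetric, positive, and equal to the identity on $U$. Therefore
\[
\tr(\nabla W\circ\nabla W)=|S^{1/2}\,\nabla^2f\,S^{1/2}|^2\ge\one_U|\nabla^2f|^2 .
\]
Integrating \eqref{eq:bochner} and using \eqref{eq:EL} and \eqref{eq:elem} gives the first inequality.

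The function $v$ is Lipschitz, with $|\nabla v|\le\one_U|\nabla^2f|$ almost everywhere. Hence
\[
\int v^4\le\int v^2\la W,\nabla f\ra=-\int f\,\big(v^2\dv W+2v\la\nabla v,W\ra\big)\le3\sqrt{\mathsf H}\,\|v^2\|_2 ,
\]
which proves \eqref{eq:H1}.

Now multiply \eqref{eq:bochner} by $v^2$ and integrate. On $U$ we have $\nabla_WW=v\nabla v$. So the left-hand side contributes
\[
-2\int v^2|\nabla v|^2+2\int v\la\nabla v,W\ra\dv W\le\frac12\int v^2(\dv W)^2 .
\]
Moreover $\int v^2(\dv W)^2\le4s^{-3}$ and $\int\Ricm v^2|W|^2\le8K^4\Lambda+K^2$. This bounds the first term of \eqref{eq:H2}. For the second one,
\[
\int v^4e=-\int f\big(v^4\dv W+4v^3\la\nabla v,W\ra\big)\le\|v^3\|_2\big(\|v\dv W\|_2+4\|v\nabla v\|_2\big),
\]
and $\|v^3\|_2^2\le\int v^4e$.
\end{proof}

Since $\chi=1$ outside $B$, we always have
\begin{equation}\label{eq:competitor}
\cE(\chi f)+s^{-1}\|\chi f-h\|_2^2\le\cJ^s(h)+2\int_Bv^2+2\|\nabla\chi\|_2^2+4s^{-1}\mu(B).
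\end{equation}
We say that the parameters are \emph{tuned} if $s\le1$ and $s^{-3/4}\le K\le4s^{-3/4}$.

\begin{lemma}\label{lem:tuned}
For tuned parameters, and with $C=C(\Lambda)$,
\begin{gather}
\|\nabla\chi\|_2^2+\int_Be+K^2\mu(B)\le C,\label{eq:cap}\\
\|\sqrt s\,v\|_6\le C,\qquad s^2\|\nabla v\|_2^2\le\|h\|_2^2+C\sqrt s,\label{eq:L6}\\
\int(|Y|^2+m)\le\cJ^s(h)\le\cE^s(h)\le\int(|Y|^2+m)+C,\label{eq:values}\\
\|\nabla R_sh-Y\|_2^2+s^{-1}\|R_sh-f\|_2^2\le C.\label{eq:linear}
\end{gather}
\end{lemma}

\begin{proof}
The right-hand side of \eqref{eq:H2} is at most $CK^4$, and $v\ge K/2$ on $B$. This gives \eqref{eq:cap} and the first part of \eqref{eq:L6}. The second part follows from \eqref{eq:H1}. Outside $B$ we have $F=|Y|^2$, and $\int_BF\le C$. So \eqref{eq:values} follows from \eqref{eq:competitor}. Finally \eqref{eq:nearmin} with $w=\chi f$, together with \eqref{eq:competitor} and \eqref{eq:cap}, gives \eqref{eq:linear}.
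\end{proof}

\subsection{Transport of the energy}

\begin{lemma}\label{lem:transport}
Let $b$ be a smooth vector field and $h_\tau=T_\tau h$. Keep $K$ and $\vartheta$ fixed, and let $s=s(\tau)$ vary smoothly, with tuned parameters. Then
\[
\frac{d}{d\tau}\cJ^{s}(h_\tau)=\int\Big((|Y|^2+m)\dv b-2\la\nabla_Yb,Y\ra-\frac{s'}{s}m\Big)+\mathrm{Err},
\]
where $Y$ and $m$ are attached to $h_\tau$, and $|\mathrm{Err}|\le C(\Lambda)\|b\|_\infty s^{-3/4}$.
\end{lemma}

\begin{proof}
The functional $\cJ^s$ is the Moreau envelope of a convex functional on $L^2$. It is therefore $C^1$ in $(s,h)$, with gradient $2(h-f)/s$ in $h$ and derivative $-s^{-1}\int m$ in $s$. Since $\partial_\tau h_\tau=-\la b,\nabla h_\tau\ra$, the variation of $h$ contributes
\[
\frac2s\int(f-h_\tau)\la b,\nabla h_\tau\ra=2\int\dv W\,\la b,\nabla f\ra+\int m\dv b .
\]
In the first integral on the right, write $b=c+(1-\chi^2)b$ with $c=\chi^2b$. We have $|\dv W|\le2/s$, and $|\nabla f|\le2e/K$ on $B$. So the second summand contributes at most $C\|b\|_\infty/(sK)$.

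Near $\supp c$ we have $W=\nabla f$, hence
\[
2\int\dv W\,\la c,\nabla f\ra=\int|\nabla f|^2\dv c-2\la\nabla_{\nabla f}c,\nabla f\ra .
\]
The terms in which $b$ is differentiated are those of the statement. By \eqref{eq:cap}, the others are bounded by $C\|b\|_\infty K^2\|\nabla\chi\|_2\,\mu(B)^{1/2}\le C\|b\|_\infty K$.
\end{proof}

\subsection{Commutator estimates}
The next two statements involve only the linear resolvent. By approximation it suffices to prove them for smooth functions. The constants depend on $n$, $\Lambda$ and a bound for $\|b\|_\infty+\|\nabla b\|_2$.

\begin{prop}\label{prop:comm}
Let $h,q$ be measurable, with $|h|,|q|\le1$ and $\min(\|h\|_2^2,\|q\|_2^2)\le a$. For $s,\ell\in(0,1]$,
\[
\Big|\int q\,(R_sT_\ell h-T_\ell R_sh)\Big|\le C\ell\,(a+\ell)^{1/8}+Cs^{1/8}.
\]
\end{prop}

\begin{proof}
We may assume $a\le1$. Let $q_0=T_{-\ell}q$ and $h^\pm=(h\pm q_0)/2$. By \eqref{eq:Es},
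\[
s\cE^s(T_\tau h^+)-s\cE^s(T_\tau h^-)=\int T_\tau q_0\,(T_\tau h-R_sT_\tau h).
\]
Take $K=s^{-3/4}$, and let $P^\pm$ be the pair $(\sqrt s\,Y,\ f-T_\tau h^\pm)$ attached to $T_\tau h^\pm$. These pairs are bounded in $L^6$ by \eqref{eq:L6}.

By \eqref{eq:linear}, up to an error $C\sqrt s$ in $L^2$, the sum $P^++P^-$ equals $(\sqrt s\nabla R_s,R_s-1)T_\tau h$. The difference $P^+-P^-$ is given in the same way by $T_\tau q_0$. By \eqref{eq:Es} and \eqref{eq:flow}, for $\tau\in[0,\ell]$ one of the two has squared $L^2$ norm at most $C(a+\ell+s)$. Since $\|\cdot\|_4\le\|\cdot\|_2^{1/4}\|\cdot\|_6^{3/4}$, we obtain
\[
\big\|\,|P^++P^-|\,|P^+-P^-|\,\big\|_2\le C(a+\ell+s)^{1/8}.
\]
After multiplication by $s$, the integrand of Lemma~\ref{lem:transport} is a quadratic form in $P^\pm$ with coefficients bounded by $C|\nabla b|$. Subtract the two identities, integrate over $[0,\ell]$, and use \eqref{eq:values} at both ends. This gives
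\[
\Big|\int q\,(T_\ell h-R_sT_\ell h)-\int q_0(h-R_sh)\Big|\le C\ell(a+\ell+s)^{1/8}+Cs^{1/4}.
\]
Finally, by \eqref{eq:flow}, the second integral differs from $\int q\,(T_\ell h-T_\ell R_sh)$ by at most $C\ell(a+\ell)^{1/2}$.
\end{proof}

\begin{cor}\label{cor:grad}
Let $h$ be measurable with $|h|\le1$, and put $G(h)=s|\nabla R_sh|^2$. For $s,\ell,\eta\in(0,1]$ and $\sigma=\eta^2s$,
\begin{align}
\|G(h)-R_\sigma G(h)\|_1&\le C\eta\|h\|_2^2+C\sqrt s,\label{eq:G1}\\
\|R_\sigma G(T_\ell h)-T_\ell R_\sigma G(h)\|_1&\le C\eta^{-2}\big(\ell(\|h\|_2^2+\ell)^{1/8}+s^{1/8}\big).\label{eq:G2}
\end{align}
\end{cor}

\begin{proof}
By \eqref{eq:cap} and \eqref{eq:linear}, $\|G(h)-sv^2\|_1\le C\sqrt s$. If $r_\sigma$ is the kernel of $R_\sigma$, the Cauchy--Schwarz inequality gives
\[
\|v^2-R_\sigma v^2\|_1\le\iint r_\sigma(x,y)\,|v(x)^2-v(y)^2|\le2\|v\|_2\big(2\sigma\cE(v)\big)^{1/2}.
\]
As $s\|v\|_2^2\le\|h\|_2^2$, we get \eqref{eq:G1} from \eqref{eq:L6}.

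Next let $w=R_sh$. Expanding $w^2=R_\sigma(w^2+\sigma\Delta w^2)$ gives
\[
R_\sigma G(h)=R_\sigma\big(w(h-w)\big)+\frac1{2\eta^2}\big(R_\sigma w^2-w^2\big).
\]
The operator $T_\ell$ commutes with products. So \eqref{eq:G2} follows from Proposition~\ref{prop:comm}, applied to $h$ at scale $s$, and to $w^2$ and $w(h-w)/2$ at scale $\sigma$.
\end{proof}

\section{The limit energy}

From here to the end of Section~5 we assume \eqref{L1} and \eqref{T}.

\begin{D}
A \textbf{cut gradient} is a sequence $\chi\nabla u$, where $\chi$ is smooth with values in $[0,1]$, $u$ is smooth near $\supp\chi$, and
\[
\|\nabla\chi\|_2+\sup_{\{\chi>0\}}\big(|u|+|\nabla u|\big)+\int_{\{\chi>0\}}|\nabla^2u|^2
\]
is bounded along the sequence.
\end{D}

Cut gradients belong to $\cV$. Fix $K$ and keep $s$ bounded away from zero. Then, by \eqref{eq:H1}, the fields $Y$ attached to \emph{any} sequence of data form a cut gradient.

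\subsection{The carr\'e du champ}

\begin{lemma}\label{lem:tame}
If $h$ is a recovery sequence and $\eta>0$, there is a cut gradient $Y$ with $\lim\|\nabla h-Y\|_1\le\eta$.
\end{lemma}

\begin{proof}
The space $R_1L^\infty(X)$ is dense in $\cD$. If $q$ is a convergent sequence, then $R_1q$ is a recovery sequence. By linearity and density we may thus assume $h=R_1q$, with $q$ smooth and $|q|\le1$. Then $|\Delta h|\le2$ and $\cE(h)\le1$.

Take tuned parameters. We have $\int(e+m)\le\cE(h)\le1$. As in \cite{BM}, let $w$ be the truncation of $h-f$ at the levels $\pm\delta$. Since $w\dv W\le0$,
\[
\int\la\nabla h-W,\nabla(\chi w)\ra=\int\chi w\,(\Delta h+\dv W)\le2\delta .
\]
Together with \eqref{eq:cap} this gives
\[
\int_{\{|h-f|<\delta\}}\chi\,|\nabla h-\nabla f|^2\le C\delta .
\]
The set $B\cup\{|h-f|\ge\delta\}$ has measure at most $Cs^{3/2}+s/\delta^2$, and $\|\nabla h-Y\|_2\le2$. Choosing $\delta=s^{1/3}$ yields $\|\nabla h-Y\|_1\le Cs^{1/6}$.
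\end{proof}

Inner products of cut gradients converge. Hence, for recovery sequences $h$ and $h'$, the functions $\la\nabla h,\nabla h'\ra$ converge in measure, in the sense that their arctangents converge. The limit depends only on $\bar h$ and $\bar h'$, and we denote it by $\Gamma(\bar h,\bar h')$. The map $\Gamma$ is bilinear and non-negative. Writing $\Gamma(f)=\Gamma(f,f)$, we have $\int\Gamma(f)\le\cE(f)$ by Fatou's lemma.

\begin{lemma}\label{lem:calculus}
On bounded elements of $\cD$, the map $\Gamma$ satisfies the chain rule for $C^1$ functions of several variables. For bounded $f\in\cD$, $\Gamma(f)=0$ almost everywhere on $\{f=0\}$.
\end{lemma}

\begin{proof}
Let $q\in\cS$, and suppose that for each $\eta>0$ there is $Y\in\cV$ with $\lim\|\nabla q-Y\|_1\le\eta$. Let $\beta$ be smooth, with $0\le\beta'\le1$. Apply \eqref{eq:ibp} to $\beta(q)$ and $Y/\sqrt{1+|Y|^2}$:
\begin{equation}\label{eq:vanish}
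\lim\int\beta'(q)\frac{|\nabla q|^2}{\sqrt{1+|\nabla q|^2}}\le C\eta+C_Y\|\beta(\bar q)\|_2 .
\end{equation}
For the second assertion, let $q$ be a recovery sequence of $f$ and $\beta(t)=\delta\arctan(t/\delta)$. Then let $\delta\to0$, and afterwards $\eta\to0$.

For the first, let $h=(h_1,\dots,h_N)$ be bounded recovery sequences, let $H$ be $C^1$, and let $h'$ be a recovery sequence of $H(\bar h)$. Put $q=H(h)-h'$. Its gradient has the required approximations, by Lemma~\ref{lem:tame} and uniform approximation of the $\partial_iH$ by smooth functions. Since $\bar q=0$, \eqref{eq:vanish} with $\beta(t)=t$ shows that $\nabla q\to0$ in measure. This is the chain rule.
\end{proof}

\subsection{The jump measure}

\begin{prop}\label{prop:defect}
There is an absolute constant $C_0$ such that every $f\in\cD$ with $|f|\le1$ satisfies
\[
\int\Gamma(f)\le\cE(f)\le\int\Gamma(f)+C_0\Lambda_\infty .
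\]
\end{prop}

\begin{proof}
Let $h$ be a recovery sequence of $f$. Fix $s$ and $K$, not necessarily tuned, and take $\vartheta=\vartheta_\alpha\to0$. By \eqref{eq:competitor} and \eqref{eq:H1},
\[
\cE^s(h)\le\int F(|\nabla h|)+C\,\mathsf H/K^2+16/(sK)^2 .
\]
We have $F(p)\le\min(p^2,4Kp)+\vartheta p^2$. The functions $\min(|\nabla h|^2,4K|\nabla h|)$ are bounded in $L^2$, so $\lim\int F(|\nabla h|)\le\int\Gamma(f)$. For each $L>0$,
\[
K^{-2}\int\Ricm v^2\le\int(\Ricm-L)_++\frac{L}{sK^2}.
\]
Take the limit in $\alpha$ using Proposition~\ref{prop:limit}. Then let $K\to\infty$, $L\to\infty$ and $s\to0$, in this order.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Since $\cE(1)=0$, the Beurling--Deny formula \cite[Section~3.2]{FOT} has no killing term. Thus $\cE$ is the sum of a strongly local form $\cE^c$ and a jump form with measure $J$ off the diagonal. Let $f\in\cD$ be continuous. The chain rule for $\cE^c$ gives
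\[
\cE(\cos\lambda f)+\cE(\sin\lambda f)=\lambda^2\cE^c(f)+\iint|e^{i\lambda f(x)}-e^{i\lambda f(y)}|^2\di J .
\]
By Lemma~\ref{lem:calculus} and Proposition~\ref{prop:defect}, this lies between $\lambda^2\int\Gamma(f)$ and $\lambda^2\int\Gamma(f)+2C_0\Lambda_\infty$. The double integral is $o(\lambda^2)$ by dominated convergence. Hence $\cE^c(f)=\int\Gamma(f)$, and the double integral is at most $2C_0\Lambda_\infty$.

Averaging in $\lambda$ and using Fatou's lemma gives $J\{f(x)\ne f(y)\}\le C_0\Lambda_\infty$. Apply this to $f=\sum_{j\le N}t_jx_j$, average over $t\in[0,1]^N$, and let $N\to\infty$.
\end{proof}

\section{The dimension of the limit}

\subsection{Charts}
A finite family of cut gradients has a limit Gram matrix. It is a function on $X$, of rank at most $n$. Let $\rk:X\to\{0,\dots,n\}$ be the essential supremum of these ranks over all finite families. It is attained along an increasing sequence of families.

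\begin{D}
A \textbf{$k$-chart} $(u,\zeta)$ consists of a sequence $\zeta\in\cS$ of smooth functions with values in $[0,1]$, and a sequence of smooth maps $u:O\to\R^k$ defined on open neighbourhoods of $\supp\zeta$. We require that
\[
\tfrac12\le\big(\la\nabla u_i,\nabla u_j\ra\big)_{i,j}\le2\quad\text{on }O,
\]
and that $\sup_O|u|+\int_O|\nabla^2u|^2$ be bounded.
\end{D}

The fields $\zeta\nabla u_j$ are cut gradients, so $\rk\ge k$ on $\{\bar\zeta>0\}$.

\begin{lemma}\label{lem:charts}
For all $k$ and $\delta>0$ there is a $k$-chart with $\mu(\{\rk\ge k\}\setminus\{\bar\zeta=1\})\le\delta$.
\end{lemma}

\begin{proof}
For $k=0$ take $\zeta=1$. Otherwise choose cut gradients $Y_i=\chi_i\nabla w_i$ whose limit Gram matrix has rank at least $k$ on $\{\rk\ge k\}$, up to measure $\delta/2$. Let $\Psi=\big((\chi_i),(\la Y_i,Y_j\ra)\big)$. Its components are in $\cS$.

Let $\mathcal O$ be the open set of pairs $(c,G)$ for which there is a set $I$ of $k$ indices such that $c_i>0$ for $i\in I$ and $(G_{ij})_{i,j\in I}$ is positive definite. Since $|Y_i|\le C\chi_i$, the limit $\bar\Psi$ lies in $\mathcal O$ wherever the rank is at least $k$. Each point of $\mathcal O$ has a neighbourhood on which
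\[
\tfrac12<L\,(G_{ij}/c_ic_j)_{i,j\in I}\,L^{T}<2
\]
for a fixed set $I$ and a fixed matrix $L$.

By inner regularity there are finitely many disjoint open sets $\mathcal O_l$ of this kind, and a compact subset $\mathcal C$ of their union, such that $\mu\{\bar\Psi\in\mathcal O\setminus\mathcal C\}\le\delta/2$. Let $\beta$ be a smooth cut-off equal to $1$ on $\mathcal C$ and compactly supported in $\bigcup\mathcal O_l$. Take $\zeta=\beta(\Psi)$, and $u=L_l(w_i)_{i\in I_l}$ on $\Psi^{-1}(\mathcal O_l)$.
\end{proof}

\subsection{Invariance under flows}

\begin{theorem}\label{thm:dim}
For each $k$, the indicator function of $\{\rk\le k\}$ belongs to $\cD$.
\end{theorem}

\begin{proof}
We may assume $k<n$. Choose a sequence $A$ of measurable sets with $\one_A\to\one_{\{\rk\le k\}}$. Let $b\in\cV$ and $0<\ell\le1$. Put
\[
S=A\cap\Phi_\ell(A^c),\qquad S'=\Phi_{-\ell}(S)\subset A^c,
\]
and
\[
\mm=\lim\mu(S'),\qquad \eps=\ell\,(\mm+\ell)^{1/8}.
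\]
The main point is to show that $\mm\le C\eps$.

We use two more parameters, $s$ and $\delta$. We write $O(\eps)$ for any quantity $q$ with
\[
\limsup_{\delta\to0}\ \limsup_{s\to0}\ \lim|q|\le C\eps ,
\]
where $C$ depends only on $n$, $\Lambda$ and the bounds on $b$. By \eqref{eq:flow}, the map $\Phi_\ell$ changes the measure of any subset of $S'$ by $O(\eps)$.

\medskip
\textbf{Step 1: a cut-off function for $S'$.} By Proposition~\ref{prop:limit} and the strong continuity of the limit resolvent, $\lim\int_{A^c}R_s\one_A$ tends to zero with $s$. Thus $\int_{S'}R_s\one_A$ and $\int_SR_s\one_{A^c}$ are $O(\eps)$. Proposition~\ref{prop:comm} for the field $-b$, followed by \eqref{eq:flow}, gives
\[
\int_{S'}R_sT_{-\ell}\one_{A^c}=\int T_{-\ell}(\one_S\,R_s\one_{A^c})+O(\eps)=O(\eps).
\]
Since $1-\one_{S'}\le\one_A+T_{-\ell}\one_{A^c}$, we find $\int_{S'}(1-R_s\one_{S'})=O(\eps)$. By \eqref{eq:Es}, the function $\omega=R_s\one_{S'}$ therefore satisfies
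\begin{equation}\label{eq:omega}
\|\omega-\one_{S'}\|_2^2+s\|\nabla\omega\|_2^2=O(\eps).
\end{equation}

\textbf{Step 2: independent waves on $S'$.} Let $(u,\zeta)$ be a $(k+1)$-chart given by Lemma~\ref{lem:charts} with this $\delta$. For $1\le j\le k+1$ put
\[
\theta=\omega\zeta,\qquad w_j=\theta\,e^{iu_j/\sqrt s},\qquad h_j=(1+|\nabla u_j|^2)\,w_j .
\]
Then $|h_j|\le3$ and $\|h_j\|_2^2\le9\mu(S')$. A direct computation gives
\[
w_j+s\Delta w_j-h_j=-s\dv\big(e^{iu_j/\sqrt s}\nabla\theta\big)-i\sqrt s\,e^{iu_j/\sqrt s}\dv(\theta\nabla u_j).
\]
Test this equation with the conjugate of $w_j-R_sh_j$ and use \eqref{eq:omega}. We obtain
\[
\big\|\sqrt s\,\nabla R_sh_j-iw_j\nabla u_j\big\|_2^2\le Cs\Big(\|\nabla\theta\|_2^2+\int_O|\nabla^2u|^2\Big)=O(\eps).
\]
Let $\mathbf G(h)$ be the Hermitian Gram matrix of the fields $\sqrt s\,\nabla R_sh_j$. We have $\int_{S'}(1-\theta)^2=O(\eps)$. Hence $\mathbf G(h)\ge\frac14$ on $S'$, outside a set of measure $O(\eps)$.

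\medskip
\textbf{Step 3: transport of the waves.} By polarization, Corollary~\ref{cor:grad} applies to the entries of $\mathbf G$. Fix $\eta\in(0,1]$ and let $\sigma=\eta^2s$. Note that $\|T_\ell h_j\|_2^2\le9\mm+O(\eps)$ by \eqref{eq:flow}. Each of the following statements holds outside a set of measure $C\eta\mm+\eta^{-2}O(\eps)$:
\begin{itemize}
\item $R_\sigma\mathbf G(h)\ge\frac15$ on $S'$, by \eqref{eq:G1};
\item $T_\ell R_\sigma\mathbf G(h)\ge\frac15$ on $S$, by \eqref{eq:flow};
\item $R_\sigma\mathbf G(T_\ell h)\ge\frac16$ on $S$, by \eqref{eq:G2};
\item $\mathbf G(T_\ell h)\ge\frac17$ on $S$, by \eqref{eq:G1}.
\end{itemize}

On the other hand, fix $s$ and apply \eqref{eq:linear} to smooth approximations of the data. The real and imaginary parts of $\sqrt s\,\nabla R_sT_\ell h_j$ are within $C\sqrt s$, in $L^2$, of cut gradients. On $\{\rk\le k\}$ the limit Gram matrix of these cut gradients has rank at most $k$. The same then holds for any complex linear combinations of them. So the inequality $\mathbf G(T_\ell h)\ge\frac17$ can hold only on a subset of $A$ of limit measure at most $Cs$.

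Since $S\subset A$, we conclude that $\mm\le C\eta\mm+C\eta^{-2}\eps$. For $\eta$ small this gives $\mm\le C\ell(\mm+\ell)^{1/8}$. Hence $\mm\le C\ell$, and then
\begin{equation}\label{eq:98}
\lim\mu\big(A\cap\Phi_\ell(A^c)\big)\le C\ell^{9/8}.
\end{equation}

\textbf{Step 4: conclusion.} By the mean value theorem there are $\tau=\tau_\alpha\in[0,\ell]$ such that
\[
\ell\int T_\tau\one_{A^c}\,\dv b=\mu(\Phi_\ell(A^c))-\mu(A^c)\le\mu(S).
\]
Apply \eqref{eq:98} to the fields $(\tau/\ell)b$ and use \eqref{eq:flow}. This gives $\lim\|T_\tau\one_{A^c}-\one_{A^c}\|_1\le C\ell$. Therefore $\lim\int_{A^c}\dv b\le C\ell^{1/8}$. Letting $\ell\to0$ and changing the sign of $b$, we get
\begin{equation}\label{eq:nodiv}
\lim\int_A\dv b=0\qquad\text{for all }b\in\cV .
\end{equation}

Now let $h$ be a sequence of smooth functions with values in $[0,1]$ converging to $\one_{\{\rk\le k\}}$, and take tuned parameters. By \eqref{eq:EL},
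\[
\int(e+m)=-\int h\dv W .
\]
Since $Y=\chi W$, estimate \eqref{eq:cap} gives
\[
\|\dv(W-Y)\|_1\le2s^{-1}\mu(B)+K\|\nabla\chi\|_2\,\mu(B)^{1/2}\le C .
\]
For fixed $s$ we have $Y\in\cV$, so $\lim\int h\dv Y=0$ by \eqref{eq:nodiv}. By \eqref{eq:values} it follows that $\cE^s(\one_{\{\rk\le k\}})\le C$ for all $s\le1$. This proves the theorem.
\end{proof}

We call a $k$-chart \emph{adapted} if $\rk=k$ almost everywhere on $\{\bar\zeta>0\}$. In Lemma~\ref{lem:charts} we may now multiply $\zeta$ by a recovery sequence of $\one_{\{\rk\le k\}}$. Thus $\{\rk=k\}$ is covered, up to a null set, by the sets $\{\bar\zeta=1\}$ of countably many adapted $k$-charts.

Given an adapted chart, let $\Pi$ be the orthogonal projection onto the span of the $\nabla u_j$. For any cut gradient $Y$, the Gram determinant of $(\zeta\nabla u_1,\dots,\zeta\nabla u_k,Y)$ is comparable to $\zeta^{2k}|Y-\Pi Y|^2$. Its limit vanishes on $\{\bar\zeta>0\}$. Since $Y$ is bounded,
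\begin{equation}\label{eq:horizontal}
\lim\int\zeta\,|Y-\Pi Y|^2=0 .
\end{equation}

\section{Rectifiability}

Fix an adapted $k$-chart $(u,\zeta)$. Constants may now depend on it. The case $k=0$ is included, $\R^0$ being a point of mass one.

Let $\zeta_1=\beta_1(\zeta)$ and $\zeta_2=\beta_2(\zeta)$, where $\beta_1,\beta_2$ are smooth with values in $[0,1]$ and
\[
\beta_1(0)=0,\qquad\beta_1=1\text{ on }[\tfrac14,1],\qquad\beta_2=0\text{ on }[0,\tfrac12],\qquad\beta_2(1)=1 .
\]
We denote by $\bar u$ a Borel representative of the limit of $\zeta_1u$. Its components belong to $\cD$. Let $Z_1,\dots,Z_k$ be the fields in the span of the $\nabla u_i$ such that $\la Z_j,\nabla u_i\ra=\delta_{ij}$. Put
\[
Q=|\nabla\zeta|+\one_O|\nabla^2u| .
\]
The sequence $Q$ is bounded in $L^2$. On $O$ we have $|Z_j|\le C$ and $|\nabla Z_j|\le CQ$.

\subsection{Conditional measures}
For a Borel function $f\in\cD$ with $|f|\le1$, put $\dist_f(x,y)=\dist(x,y)+|f(x)-f(y)|$.

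\begin{lemma}\label{lem:BV}
There is a disintegration $\bar\zeta_2\mu=\int_{\R^k}\nu_z\di z$ into finite measures $\nu_z$ carried by $\bar u^{-1}(z)$. For each $f$ as above, there is an almost everywhere finite function $\mathcal M$ on $\R^k$ such that
\[
|\nu_z(G)-\nu_{z'}(G)|\le|z-z'|\,\big(\mathcal M(z)+\mathcal M(z')\big)
\]
for all $z,z'$ outside a null set, and all $G$ that are $1$-Lipschitz for $\dist_f$ and bounded by $1$.
\end{lemma}

\begin{proof}
We may assume $k\ge1$. Let $h$ be a recovery sequence of $f$. Extend $G$ from the graph of $f$ to $\mathbf Q\times[-1,1]$, and put $q=G(\pi_\alpha,h)$. Then $|\nabla q|\le P:=|\nabla h|+\sum_jc_j|\nabla\phi_j|$, and $P$ is bounded in $L^2$. For a test function $\psi$ on $\R^k$,
\[
\Big|\int\zeta_2q\,(\partial_j\psi)(u)\Big|=\Big|\int\psi(u)\dv(\zeta_2qZ_j)\Big|\le C\int_O|\psi(u)|\,(P+Q).
\]
Let $\Theta$ be the weak limit of the measures $u_\#(\one_O(P+Q)\mu_\alpha)$. The distributional gradient of $\bar u_\#(G\bar\zeta_2\mu)$ is bounded by $C\Theta$, so this measure is a $BV$ function.

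For $G=1$ this gives the disintegration. In general the $BV$ function is $z\mapsto\nu_z(G)$. At its Lebesgue points it satisfies the stated inequality, with $\mathcal M$ a multiple of the maximal function of $\Theta$. Finally, the family of admissible $G$ is separable for the uniform norm.
\end{proof}

\subsection{The fibres are atomic}

\begin{theorem}\label{thm:atoms}
For almost every $x\in\{\bar\zeta=1\}$ we have $\nu_{\bar u(x)}(\{x\})>0$.
\end{theorem}

\begin{proof}
Let $E\subset\{\bar\zeta=1\}$ be the set where this fails. The conditional measures of $\mu$ on $E$ have no atoms. Embed $X$ in $\R$ by a Borel map, and compose the conditional distribution function with the Rademacher functions. We obtain functions $\bar h^1,\bar h^2,\dots$ such that
\begin{equation}\label{eq:rademacher}
|\bar h^i|=\one_E,\qquad\int\bar h^i\bar h^j\,\beta(\bar u)\di\mu=0\quad\text{for $i\ne j$ and bounded $\beta$}.
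\end{equation}
Choose smooth sequences $p\to\one_E$ and $h^i\to\bar h^i$ with $|h^i|\le p\le\zeta_2$.

Fix a smooth function $\psi\not\equiv0$ on $\R^k$, with values in $[0,1]$ and supported in the unit ball. Let $\eps,r_0>0$ be small, and let $\sigma=2^{-l}r_0$ for some $l\in\N$. For $z\in\R^k$ consider the dilation field
\[
b^z=\zeta_1\sum_j(u_j-z_j)Z_j .
\]
It satisfies
\begin{equation}\label{eq:dilation}
du(b^z)=\zeta_1(u-z),\qquad|\nabla b^z-\zeta_1\Pi|\le C|u-z|\,Q .
\end{equation}
Let $T^z_\tau$ be the transport along $b^z$, and put $\psi^z=\psi((u-z)/\sigma)$. For $|q|\le p$ and $\rho\in[\sigma,r_0]$ define
\[
q^z_\rho=T^z_{\log(\rho/\sigma)}(q\,\psi^z).
\]
Then $|q^z_\rho|\le p^z_\rho\le1$. These functions vanish unless $z$ lies in a fixed bounded set. By \eqref{eq:dilation} they are supported in $\supp\zeta_1\cap\{|u-z|\le\rho\}$. Hence, at every point,
\begin{equation}\label{eq:overlap}
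\int p^z_\rho\di z\le C\rho^k .
\end{equation}
Below, $o(1)$ denotes a quantity that tends to zero in $\alpha$ when $\eps,r_0,\sigma$ are fixed. No constant depends on $r_0$, $\sigma$ or $i$.

\medskip
\textbf{Step 1: conservation of mass.} By \eqref{eq:dilation}, on the support of $p^z_\rho$ we have $\dv b^z-k=k(\zeta_1-1)+O(\rho Q)$. Therefore
\[
\rho\frac{d}{d\rho}\Big(\rho^{-k}\int(1-\zeta_2)p^z_\rho\Big)\le C\rho^{1-k}\int p^z_\rho\,Q .
\]
Integrate in $z$ and $\rho$, using \eqref{eq:overlap} and $\int(1-\zeta_2)p\to0$. We get
\begin{equation}\label{eq:leak}
\rho^{-k}\iint(1-\zeta_2)\,p^z_\rho\di\mu\di z\le C\rho+o(1).
\end{equation}
The same formula for $\dv b^z$ shows that, for all $z$ and all $q$ with $|q|\le p$,
\begin{equation}\label{eq:mass}
\Big|r_0^{-k}\int q^z_{r_0}-\sigma^{-k}\int q\,\psi^z\Big|\le D(z),
\end{equation}
where
\[
D(z)=C\int_\sigma^{r_0}\rho^{-k}\int p^z_\rho\,(1-\zeta_2+\rho Q)\di\mu\,\frac{d\rho}{\rho}.
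\]
By \eqref{eq:overlap} and \eqref{eq:leak}, $\int D(z)\di z\le Cr_0+o(1)$.

\medskip
\textbf{Step 2: almost monotonicity.} Let $h$ be one of the $h^i$, and put
\[
\mathsf E(\rho)=\rho^{2-k}\int\cE^{\eps\rho^2}(h^z_\rho)\di z .
\]
We claim that, for $\sigma\le r\le r_0/2$ and $\gamma=2/(n+3)$,
\begin{equation}\label{eq:mono}
\mathsf E(2r)\le\mathsf E(r)+C_\eps r^\gamma+o(1).
\end{equation}

The errors in Section~2 are global, so we treat many centres at once. Let $L=r^{-1/(n+3)}$; we may assume $L\ge2$. Let $\eta$ be a smooth cut-off on $\R^k$, equal to $1$ on the unit ball and supported in the ball of radius $2$. Fix a lattice $\mathcal Z=z_0+10Lr\,\Z^k$ and a sign for each of its points. For $\rho\in[r,2r]$ put
\[
H_\rho=\sum_{z\in\mathcal Z}\pm h^z_\rho,\qquad
b=\sum_{z\in\mathcal Z}\eta\Big(\frac{u-z}{2Lr}\Big)b^z,\qquad
\xi=1-\zeta_2\sum_{z\in\mathcal Z}\eta\Big(\frac{u-z}{Lr}\Big).
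\]
In each sum the supports are disjoint. So $|H_\rho|\le1$, and $H_\rho$ is transported by $b$ in the time $\log\rho$. Moreover
\[
|b|\le CLr,\qquad|\nabla b|\le C+CLrQ,\qquad|\nabla\xi|\le\frac{C}{Lr}+CQ .
\]
On $\{\xi<1\}$ we have $\zeta\ge\frac12$ and $|\nabla b-\Pi|\le CLrQ$. On $\supp H_\rho$ we have $\xi=1-\zeta_2$.

Apply Lemma~\ref{lem:transport} to $H_\rho$, with $s=\eps\rho^2$ and $K=(\eps r^2)^{-3/4}$. Here $s'/s=2$. If $\nabla b$ were equal to $\Pi$, the integrand would be
\[
k(|Y|^2+m)-2|\Pi Y|^2-2m=(k-2)(|Y|^2+m)+2|Y-\Pi Y|^2 .
\]
So, everywhere, the actual integrand is at most
\begin{equation}\label{eq:integrand}
\big(k-2+C\xi^2+CLrQ\big)(|Y|^2+m)+4\zeta|Y-\Pi Y|^2 .
\end{equation}
We estimate the three error terms in turn.

First, $\||Y|^2+m\|_2\le C/s$ by \eqref{eq:L6}. The term with $Q$ therefore contributes at most $C_\eps L/r$. The same bound holds for the error in Lemma~\ref{lem:transport}.

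Second, the last term of \eqref{eq:integrand} contributes $o(1)$, uniformly in $\rho$, $z_0$ and the signs. Indeed \eqref{eq:horizontal} applies to any choice of these as functions of $\alpha$.

Third, test \eqref{eq:EL} with $\xi^2f$. Since $|W|^2\le e$ and $2f(f-H_\rho)\ge(f-H_\rho)^2-H_\rho^2$, we get
\[
\int\xi^2(e+m)\le4\int f^2|\nabla\xi|^2+s^{-1}\int\xi^2H_\rho^2 .
\]
As $|f|\le1$ and $\|f\|_2\le\|H_\rho\|_2$, the right-hand side is at most $C+C_\eps r^{-2}\Sigma(\rho)$, where
\[
\Sigma(\rho)=\sum_{z\in\mathcal Z}\int p^z_\rho\,(L^{-2}+1-\zeta_2).
\]

Combining these bounds with \eqref{eq:values} gives
\[
\rho\frac{d}{d\rho}\Big(\rho^{2-k}\cJ^{\eps\rho^2}(H_\rho)\Big)\le C_\eps r^{-k}\big(Lr+\Sigma(\rho)\big)+o(1).
\]
Integrate over $[r,2r]$, and use \eqref{eq:values} to replace $\cJ^s$ by $\cE^s$ at both ends. Since $\cE^s$ is quadratic, its average over the signs is $\sum_{z\in\mathcal Z}\cE^s(h^z_\rho)$. Finally integrate in $z_0$ over a cube of side $10Lr$. By \eqref{eq:overlap} and \eqref{eq:leak},
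\[
\mathsf E(2r)\le\mathsf E(r)+C_\eps\big(L^{k+1}r+L^{-2}+r\big)+o(1).
\]
This is \eqref{eq:mono}.

\medskip
\textbf{Step 3: the initial energy.} There are $h'\in\cS$ with $|h'|\le\zeta_2$ and $\lim\|h-h'\|_2$ arbitrarily small. Use $h'\psi^z$ as a competitor in \eqref{eq:Es}:
\[
\mathsf E(\sigma)\le4\int_{\R^k}|\nabla\psi|^2+C\sigma^2\cE(h')+C\eps^{-1}\|h-h'\|_2^2 .
\]
Put $C_1=1+4\int|\nabla\psi|^2$, and sum \eqref{eq:mono} over the dyadic scales. For each $i$, and for $\sigma$ small enough depending on $i$ and $\eps$,
\begin{equation}\label{eq:finalenergy}
\lim\mathsf E(r_0)\le C_1+C_\eps r_0^\gamma .
\end{equation}

\textbf{Step 4: use of tightness.} Let $s=\eps r_0^2$. Choose a finite set $I$ such that every element of $\cK_\alpha(1/s)$ is within $r_0^{k+1}$ of some $\phi_j$ with $j\in I$. The set $I$ depends only on $\eps$ and $r_0$.

Let $w=(h^i)^z_{r_0}$. Then $R_sw\in\cK_\alpha(1/s)$ and $\|w\|_2^2=s\cE^s(w)+\int wR_sw$. Hence
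\[
r_0^{-k}\|w\|_2^2\le\eps r_0^{2-k}\cE^s(w)+r_0+\max_{j\in I}r_0^{-k}\Big|\int w\phi_j\Big| .
\]
Let $\phi_j^z=T^z_{\log(\sigma/r_0)}\phi_j$. This function is bounded by $1$ and does not depend on $i$. Applying \eqref{eq:mass} to $q=(h^i)^2\psi^z$ and to $q=h^i\phi^z_j$, we obtain
\begin{equation}\label{eq:last}
\begin{split}
\sigma^{-k}\int(h^i\psi^z)^2\le{}&\eps r_0^{2-k}\cE^s(w)+r_0+2D(z)\\
&+\sum_{j\in I}\sigma^{-k}\Big|\int h^i\psi^z\phi^z_j\Big| .
\end{split}
\end{equation}
For each $j$ and $N$,
\[
\sum_{i\le N}\Big|\int h^i\psi^z\phi_j^z\Big|\le\max_\pm\int\Big|\sum_{i\le N}\pm h^i\Big|\,\psi^z .
\]
The right-hand side is equicontinuous in $z$, so it converges uniformly. By \eqref{eq:rademacher} and the Cauchy--Schwarz inequality, its limit is at most $\sqrt N\int_E\psi((\bar u-z)/\sigma)\di\mu$.

Take $\sigma$ so small that \eqref{eq:finalenergy} holds for all $i\le N$. Average \eqref{eq:last} over $i\le N$, integrate over the bounded set of relevant $z$, and pass to the limit:
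\[
\mu(E)\int_{\R^k}\psi^2\le C_1\eps+C_\eps r_0^\gamma+C|I|N^{-1/2}.
\]
Letting $N\to\infty$, then $r_0\to0$, then $\eps\to0$, we find $\mu(E)=0$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)--(iv)]
It is enough to construct charts on the set $\{\bar\zeta=1\}$ of an adapted $k$-chart.

\medskip
\textbf{Step 1: Lipschitz inverses.} Let $f$ and $\mathcal M$ be as in Lemma~\ref{lem:BV}. For $l,j\in\N$, let $S_{l,j}$ be the set of $x$ such that $z=\bar u(x)$ is outside the exceptional null set and
\[
\mathcal M(z)\le l,\qquad\nu_z(\{x\})\ge\frac1l,\qquad\nu_z\big(\{0<\dist_f(x,\cdot)<2/j\}\big)\le\frac1{2l}.
\]
By Theorem~\ref{thm:atoms}, these sets cover almost all of $\{\bar\zeta=1\}$.

Let $x,x'\in S_{l,j}$ with $\rho=\dist_f(x,x')\le1/j$. Let $z,z'$ be their images, and put $G=(\rho-\dist_f(x,\cdot))_+$. Then $\nu_z(G)\ge\rho/l$ and $\nu_{z'}(G)\le\rho/2l$. Lemma~\ref{lem:BV} gives
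\[
\dist_f(x,x')\le4l^2|\bar u(x)-\bar u(x')| .
\]
With $f=0$, we obtain countably many disjoint Borel sets $X_i$ on which $u_i:=\bar u|_{X_i}$ is injective with a Lipschitz inverse. The image of $\mu$ under $u_i$ has the positive density $\nu_z(\{u_i^{-1}(z)\})$ on $u_i(X_i)$.

For general $f$, the function $f\circ u_i^{-1}$ is Lipschitz on each of countably many sets covering almost all of $u_i(X_i)$. By Whitney's theorem \cite[3.1.16]{Fed}, after a further subdivision it agrees on each of them with a $C^1$ function $H$. In particular it is approximately differentiable almost everywhere.

\medskip
\textbf{Step 2: the metric.} By Lemma~\ref{lem:calculus}, almost everywhere on $\{f=H(\bar u)\}$ we have
\[
\Gamma(f)=\sum_{a,b}\Gamma(\bar u_a,\bar u_b)\,\partial_aH(\bar u)\,\partial_bH(\bar u).
\]
Let us check that the matrix $\Gamma(\bar u_a,\bar u_b)$ is positive definite. Let $t\in\R^k$ be a unit vector, $h$ a recovery sequence of $t\cdot\bar u$, and $q\in\cS$ smooth and non-negative. Apply \eqref{eq:ibp} to the function $h-\zeta_1\,t\cdot u$, whose limit is zero, and to the field $q\zeta_2\nabla(t\cdot u)$. This gives
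\[
\frac12\int\bar q\,\bar\zeta_2\le\sqrt2\int\bar q\,\bar\zeta_2\sqrt{\Gamma(t\cdot\bar u)} .
\]
So $\Gamma(t\cdot\bar u)\ge\frac18$ on $\{\bar\zeta=1\}$. We let $g_i$ be the inverse matrix. This proves (iii) for bounded $f$. The general case follows, because the truncations of $f$ converge to $f$ in $\cD$.

\medskip
\textbf{Step 3: bi-Lipschitz charts.} The coordinates $x_j$ span a dense subspace of $\cD$, and the components of $\bar u$ lie in $\cD$. By (iii), the approximate differentials of the $x_j\circ u_i^{-1}$ therefore span the dual of $\R^k$ almost everywhere. Subdivide $X_i$ so that, on each piece, some $k$ of these functions agree with a $C^1$ map whose differential is invertible. Such a map is locally bi-Lipschitz. After a last subdivision $u_i$ is thus Lipschitz, which proves (ii).

By construction $X^k=\{\rk=k\}$ up to a null set. Assertion (iv) follows from Theorem~\ref{thm:dim}, Lemma~\ref{lem:calculus} and Proposition~\ref{prop:defect}.
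\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Lp}]
Since $(\Ricm-L)_+\le L^{1-p}\Ricm^p$, we have $\Lambda_\infty=0$. Hence $J=0$ and $\cE(\one_{X^k})=0$. A uniform spectral gap passes to the limit along recovery sequences. It then forces $\one_{X^k}$ to be constant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:maps}]
Apply Theorem~\ref{thm:main} to a subsequence along which the image measures converge. The arctangents of the components of $F_\alpha$ belong to $\cS$, so they have limits in $\cD$. These limits lie in $(-\pi/2,\pi/2)$ almost everywhere, because $F_\alpha$ is bounded in $L^2$. By Step~1 above, they are Lipschitz functions of the charts on countably many sets covering almost all of $X$.
\end{proof}

\section{Sharpness of the assumptions}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Fix a rotationally symmetric metric on $\R\times\mathbb S^{n-1}$ whose two ends are isometric to $\R^n\setminus B_1$. We call it the neck. For $R>1$, consider the region between the two spheres of radius $R$. Let $\kappa_R$ be the least Dirichlet integral on this region of a function whose means on the two spheres differ by $1$. By symmetry it is attained by a radial function. Since $n\ge3$, $\kappa_R$ decreases to a limit $\kappa>0$.

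\medskip
\textbf{Step 1: finite graphs.} Let $m_i$ be the vertex masses. For $\eps>0$ take cubical flat tori of volumes $m_i\eps^n$. For each edge define $r_{ij}$ by
\[
\kappa\,r_{ij}^{n-2}=c_{ij}\,\eps^n ,
\]
so that $r_{ij}/\eps\to0$. Remove a ball of radius $r_{ij}$ from the tori $i$ and $j$, and glue in the central part of the neck, scaled by $r_{ij}$. In each torus we keep the centres at mutual distances comparable to $\eps$.

The resulting manifold $M_\eps$ has volume $(1+o(1))\eps^n$. It is flat away from the necks, so for small $\eps$
\begin{equation}\label{eq:cost}
\int_{M_\eps}\Ricm^p\di\mu\le C\eps^{-n}\sum r_{ij}^{n-2p}=C(n,p)\sum c_{ij}\,r_{ij}^{2-2p}.
\end{equation}

Let $|f|\le1$ and $\cE(f)\le m$ on $M_\eps$. The Dirichlet integral of $f$ for the unnormalized volume is $O(\eps^n)$. Extend $f$ into the removed balls with a comparable Dirichlet integral, and let $f_i$ be its mean on the torus $i$. By the Poincar\'e inequality, $f$ is within $o(1)$, in $L^2(\mu)$, of the function equal to $f_i$ on the torus $i$. This gives \eqref{T}.

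By the Sobolev and trace inequalities, the mean of $f$ on the sphere of radius $Rr_{ij}$ in the torus $i$ differs from $f_i$ by at most
\[
C\big(\eps^n(Rr_{ij})^{2-n}\big)^{1/2}\le C'R^{(2-n)/2}.
\]
Letting $\eps\to0$ and then $R\to\infty$, we get
\[
\cE(f)\ge\sum c_{ij}(f_i-f_j)^2-o(1),
\]
uniformly in $f$. Conversely, prescribe constants on the tori and interpolate by the radial minimizers. The energy is then $(1+o(1))(\kappa_R/\kappa)\sum c_{ij}(f_i-f_j)^2$. So the energies $\Gamma$-converge to the energy of the graph, and they Mosco converge as in Proposition~\ref{prop:limit}. With \eqref{eq:cost} for $p=1$, this proves (i).

\medskip
\textbf{Step 2: the case $p<1$.} Apply Step~1 to the grid $(\Z/\alpha\Z)^d$, with masses $\alpha^{-d}$ and nearest neighbour conductances $\alpha^{2-d}$. The eigenvalues of these graphs satisfy $\lambda_j\ge c(d)j^{2/d}$, so the graphs themselves are tight. Choose $\eps=\eps_\alpha$ so small that the following hold:
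\begin{itemize}
\item the right-hand side of \eqref{eq:cost} is at most $1/\alpha$;
\item for $m\le\alpha$, every element of $\cK_\alpha(m)$ is within $1/\alpha$ of a function on the grid of energy at most $m+1$;
\item the $2d$ functions $\cos(2\pi x_a/\alpha)$ and $\sin(2\pi x_a/\alpha)$ on the grid are within $1/\alpha$ of functions on $M_{\eps_\alpha}$ of energy at most $C(d)$.
\end{itemize}
The second condition gives \eqref{T}. The third provides the maps $F_\alpha$.
\end{proof}

\end{document}
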